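\documentclass[reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sgn}{\operatorname{sgn}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Uniqueness of oscillating ground states]{On the uniqueness and nondegeneracy of the oscillating ground states of the Kawahara and Benjamin equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the ground state of $w''''+kw''+w=w^p$ is unique up to symmetries and nondegenerate, for every $k<2$ and every integer $p\geq2$. This includes the whole range $-2<k<2$, where the ground state changes sign infinitely often. The same result is proved for the Benjamin and Ostrovsky equations and for $(-\partial_x^2)^\sigma w+w=w^p$ with $1\leq\sigma\leq2$. As a consequence, the primary homoclinic branch computed in [B. Buffoni, A. R. Champneys and J. F. Toland, J. Dynam. Differential Equations, 8:221--279, 1996] is analytic, free of folds and bifurcations, and transverse for all $k<2$.
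\end{abstract}
\maketitle

\section{Introduction}

Our model problem is
\begin{equation}\label{ode}
w''''(x)+kw''(x)+w(x)=w(x)^p,\quad x\in\R,
\end{equation}
where $k<2$ and $p\geq2$ is an integer. For $p=2$ its decaying solutions are solitary waves of the Kawahara (fifth order KdV) equation and localized buckling modes of a strut on an elastic foundation. For $p=3$ they are stationary states of a Swift-Hohenberg equation and standing waves of the fourth order Schr\"odinger equation. An account of these models can be found in \cite{AT,BCMN,BCT,PT}.

We treat \eqref{ode} as one instance of
\begin{equation}\label{eq}
Lw=w^p\ \text{ on }\R,\qquad \widehat{Lv}=m\hat v,\qquad \hat v(\xi)=\frac1{2\pi}\int_\R v(x)e^{-ix\xi}\,dx.
\end{equation}
The standing hypotheses on the symbol are that, for $\xi\neq0$,
\begin{equation}\label{m1}
m(\xi)=a\xi^4+b\xi^2+c+\int_{[0,\infty)}\frac{(\xi^2-1)^2}{\xi^2+\lambda}\,d\mu(\lambda),
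\end{equation}
where $a\geq0$, $b,c\in\R$ and $\mu$ is a nonnegative measure with $\int(1+\lambda)^{-1}d\mu<\infty$, and
\begin{equation}\label{m2}
m(\xi)\geq c_0(1+\xi^2)\quad\text{for some }c_0>0.
\end{equation}
Condition \eqref{m1} says that $m$ is an operator convex function of $\xi^2$. The prototypes are
\begin{equation}\label{proto}
\begin{array}{lll}
m=\xi^4-k\xi^2+1, & k<2, & \text{equation \eqref{ode}},\\
m=\xi^2-2\gamma|\xi|+1, & 0\leq\gamma<1, & \text{Benjamin equation},\\
m=\xi^2+\xi^{-2}-\beta, & \beta<2, & \text{Ostrovsky equation},\\
m=|\xi|^{2\sigma}+1, & 1\leq\sigma\leq2, & \text{higher order fractional Laplacian}.
\end{array}
\end{equation}
They satisfy \eqref{m1} because $t^{-1}=2-t+(t-1)^2/t$ and
\[
t^\sigma=1+\sigma(t-1)-\frac{\sin\pi\sigma}{\pi}\int_0^\infty\frac{(t-1)^2}{t+\lambda}\,\frac{\lambda^\sigma\,d\lambda}{(1+\lambda)^2},\qquad 0<\sigma<2.
\]

Solutions of \eqref{eq} are sought in the Hilbert space $X\subset H^1(\R)$ of real functions with
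\[
A(v)=2\pi\int_\R m|\hat v|^2\,d\xi<\infty.
\]
A \emph{ground state} is a nontrivial solution whose action $\frac12A(w)-\frac1{p+1}\int w^{p+1}$ is least among all nontrivial solutions. It is \emph{nondegenerate} if the kernel of $L-pw^{p-1}$ is spanned by $w'$.

For $k\leq-2$ the operator in \eqref{ode} is a product of two second order operators that obey the maximum principle. That range has been understood for thirty years.

\begin{named}{Theorem A (\cite{AT}, \cite{BCT})}
Let $p=2$ and $k\leq-2$. Up to translations, \eqref{ode} has exactly one nontrivial homoclinic solution. It is even, and the stable and unstable manifolds of the origin meet transversally along its orbit within the zero energy level.
\end{named}

For $-2<k<2$ the origin is a saddle-focus. Homoclinic solutions then change sign infinitely often, and there can be infinitely many of them \cite{Bu,BCT}, so only a distinguished one can be unique. Buffoni, Champneys and Toland \cite{BCT} followed the solution of Theorem A numerically. They saw it persist up to $k=2$, while most other branches turn back at folds. This leads to the following question.

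\begin{named}{Problem B}
Is the ground state of \eqref{ode} unique and nondegenerate for every $k<2$? Does the solution of Theorem A continue to a branch of transverse homoclinic orbits on this whole interval?
\end{named}

The same question arises for the oscillating waves discovered by Benjamin \cite{Be1,Be2}. Their existence is known for all $\gamma<1$; see \cite{An,Be2}. To our knowledge, uniqueness and nondegeneracy in the oscillatory regimes have been reached only by perturbation of a known wave or a limiting equation \cite{ADM,ABR,BCT,KM}, or at particular parameter values by computer-assisted proofs \cite{CLN}. The general methods rest on positivity. Albert's theory \cite{Al} requires $\widehat{w^{p-1}}$ to be a P\'olya frequency function. The theorem of Frank and Lenzmann \cite{FL} concerns $(-\partial_x^2)^\sigma$ with $\sigma<1$, where ground states are positive. For \eqref{ode} with $k\leq-2$ and other powers see \cite{BCMN}, and for earlier work on the Ostrovsky equation see \cite{ZL}.

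Theorem \ref{trans} below is an analogue of a result on blow up and uses the same auxiliary function. For a solution $\phi$ of
\begin{equation}\label{lin}
\phi''''+k\phi''+V(x)\phi=0
\end{equation}
put
\begin{equation}\label{H}
H=\phi'\phi''-\phi\phi''',\qquad\text{so that}\qquad H'=(\phi'')^2+k\phi\phi''+V\phi^2.
\end{equation}
If $u''''+ku''+f(u)=0$, $\phi=u'$ and $V=f'(u)$, this is the auxiliary function of Ferreira and Moreira dos Santos \cite{FM}; a primitive of it appears in \cite[Chapter 9]{PT}. It is monotone when the discriminant $k^2-4V$ is nonpositive, and this is the basis of the following alternative, which we state for the prototype nonlinearity.

\begin{named}{Theorem C (\cite[Theorem 1.1]{FM})}
Let $f(t)=t+|t|^{q-1}t$ with $q>1$, let $0<k\leq2$, and let $u$ be a nontrivial solution of $u''''+ku''+f(u)=0$ near $0$. If $H(0)\geq0$, then $u$ blows up at a finite point to the right of $0$. If $H(0)\leq0$, it blows up at a finite point to the left of $0$.
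\end{named}

Nondegeneracy is a statement of the same type: the solutions of \eqref{lin} with $V=1-pw^{p-1}$, other than the multiples of $w'$, must be unbounded on one side. For $|k|<2$ the discriminant is negative on the tails of $w$. It is positive near the crest, so $H$ need not be monotone. We show that the total increment $\int_0^\infty H'$ is nevertheless a sum of squares, in the frequency variables, as soon as $\phi(0)=0$. Since $\phi(0)=0$ is a single linear condition, this is enough.

The second variation of the action, which for \eqref{ode} agrees with the integrated form of \eqref{H}, makes sense for all the operators in \eqref{eq}. It is
\[
Q_w(\phi)=A(\phi)-p\int_\R w^{p-1}\phi^2\,dx,\qquad\phi\in X.
\]
With it we answer Problem B affirmatively, together with its analogues for \eqref{proto}.

\begin{theorem}\label{main}
Assume \eqref{m1}, \eqref{m2} and let $p\geq2$ be an integer.
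\begin{enumerate}[i)]
\item Equation \eqref{eq} has exactly one ground state $w$ with $\hat w\geq0$. It is smooth and even, and $|w(x)|<w(0)$ for $x\neq0$. The ground states are the translates of $w$ if $p$ is even, and the translates of $\pm w$ if $p$ is odd.
\item $Q_w(\phi)\geq0$ for all $\phi\in X$ with $\phi(0)=0$. The operator $L-pw^{p-1}$ has exactly one negative eigenvalue, counted with multiplicity, and its kernel is spanned by $w'$.
\item If $p=2$ or $p$ is odd, then $w$ is the only nontrivial solution of \eqref{eq} with nonnegative Fourier transform.
\end{enumerate}
\end{theorem}

The next two theorems describe the branch of ground states and the dynamics near it.

\begin{theorem}\label{branch}
Let $I$ be an open interval and suppose that $m_\kappa=m_0+\kappa m_1$ satisfies \eqref{m1} and \eqref{m2} for each $\kappa\in I$. Let $w_\kappa$ be given by Theorem \ref{main}. Then $X$ does not depend on $\kappa$ and $\kappa\mapsto w_\kappa\in X$ is real analytic. Moreover, if $\kappa_0\in I$ and $(\kappa,v)$ is a solution of \eqref{eq} close enough to $(\kappa_0,w_{\kappa_0})$ in $I\times X$, then $v$ is a translate of $w_\kappa$.
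\end{theorem}

\begin{theorem}\label{trans}
Let $|k|<2$, let $w$ be the solution of \eqref{ode} given by Theorem \ref{main}, and set $V=1-pw^{p-1}$. Let $\phi$ be a solution of \eqref{lin} that is not a multiple of $w'$.
\begin{enumerate}[i)]
\item Suppose that $\phi(0)=0$. If $H(0)\geq0$, then $\phi$ is unbounded on $(0,\infty)$. If $H(0)\leq0$, then $\phi$ is unbounded on $(-\infty,0)$.
\item In every case $\phi$ is unbounded on $\R$. Consequently the stable and unstable manifolds of the origin meet transversally along the orbit of $w$ within the zero energy level.
\end{enumerate}
\end{theorem}

\begin{remark}
We list some consequences and some limits of these results.
\begin{enumerate}[\textbullet]
\item For $p=2$ and $k\leq-2$, our $w$ is the solution of Theorem A. Theorems \ref{branch} and \ref{trans} therefore continue that solution to all $k<2$, without folds or bifurcations, and transversality is never lost.
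\item Theorem \ref{trans} includes $k$ close to $2$. There the splitting of the invariant manifolds is smaller than any power of $2-k$; cf. \cite{GG}.
\item Benjamin's wave is unique and nondegenerate for every $\gamma\in[0,1)$. By Theorem \ref{main} iii), fixed point methods in the cone $\{\hat w\geq0\}$ and minimization of the action produce the same wave.
\item For odd $p$ the conclusions extend to complex valued ground states of $Lv=|v|^{p-1}v$; see Remark \ref{complex}.
\item Theorem \ref{main} ii) is the spectral hypothesis of the stability theory of \cite{GSS}. That theory also involves the sign of the derivative of $\|w\|_2^2$ with respect to the speed or frequency. We do not determine this sign here.
\item The proof uses that $p$ is an integer. It says nothing about other exponents or about higher space dimensions.
\end{enumerate}
\end{remark}

Theorem \ref{trans} also verifies, for every $|k|<2$, the hypothesis of the following classical result.

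\begin{named}{Theorem D (\cite{De})}
Consider a real analytic Hamiltonian system with two degrees of freedom and a saddle-focus equilibrium. Suppose that the stable and unstable manifolds meet transversally, within the energy level, along a homoclinic orbit. Then, for every $n\geq2$, the return map to a section of that level transverse to the orbit has a compact invariant set on which it is conjugate to the shift on $n$ symbols.
\end{named}

For $p=2$ this hypothesis was checked in \cite{BCT} for $k\in(-2,-2+\varepsilon)$. Buffoni and S\'er\'e \cite{BS} obtained chaotic dynamics under a condition weaker than transversality.

Two of our tools are known. The first is the rearrangement $\hat v\mapsto|\hat v|$, by which Lenzmann and Sok \cite{LS} and Bugiera, Lenzmann and Sok \cite{BLS} proved symmetry of ground states for higher order equations. Step 3 in Section \ref{sec:main} is their argument, and Lemma \ref{odd} is the second variation of their inequality. The second is the comparison of even and odd reflections for nonlocal energies, as in Lopes and Mari\c{s} \cite{LM}. Our contribution is to combine them into the sign property of Proposition \ref{key} and the gluing argument of Step 4.

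\section{On the sign of $Q_w$ and some preliminary results}\label{sec:sign}

In this section we prove the sign property of $Q_w$. Conditions \eqref{m1} and \eqref{m2} are in force from now on.

By \eqref{m2}, every $v\in X$ has $\hat v\in L^1\cap L^2$, so $v$ is continuous and vanishes at infinity. If $w$ solves \eqref{eq} and $w\in H^j$ with $j\geq1$, then $m\hat w=\widehat{w^p}$ gives $w\in H^{j+2}$. Hence $w\in H^\infty=\bigcap_jH^j$, and $Lw'=pw^{p-1}w'$ shows that $w'\in X$. In the same way, a solution $v\in X$ of $Lv=Wv$ with $W\in H^\infty$ belongs to $H^\infty$. Since $m$ is even, even and odd functions are orthogonal with respect to $A$.

Let
\[
\Sigma=\{(\xi_0,\dots,\xi_p)\in\R^{p+1};\ \xi_0+\dots+\xi_p=0\},
\]
with the measure $d\xi_1\cdots d\xi_p$, which is invariant under all permutations of the $p+1$ variables. For $v_0,\dots,v_p\in X$ we have the absolutely convergent formula
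\begin{equation}\label{prod}
\int_\R v_0\cdots v_p\,dx=2\pi\int_\Sigma\hat v_0(\xi_0)\cdots\hat v_p(\xi_p).
\end{equation}

\begin{lemma}\label{cauchy}
Let $z$ be measurable, with $|z|=1$ and $z(-\xi)=\overline{z(\xi)}$ a.e. If $z(\xi_0)\cdots z(\xi_p)=1$ a.e. on $\Sigma$, then $z(\xi)=\epsilon e^{i\alpha\xi}$ a.e., where $\alpha\in\R$, $\epsilon=\pm1$ and $\epsilon^{p+1}=1$.
\end{lemma}

\begin{proof}
The hypothesis reads $z(\xi_1)\cdots z(\xi_p)=z(\xi_1+\dots+\xi_p)$ a.e. Take $\chi\in C_c^\infty(\R)$ with $\int z\chi\neq0$. Multiplying by $\chi(\xi_2)\cdots\chi(\xi_p)$ and integrating in these variables, we see that $z$ agrees a.e. with a smooth function. For this representative the identities hold everywhere. Their logarithmic derivative in $\xi_1$ shows that $z'/z$ is constant. Thus $z=z(0)e^{i\alpha\xi}$, where $z(0)$ is real and $z(0)^{p+1}=1$.
\end{proof}

\begin{lemma}\label{pos}
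Let $w$ be a nontrivial solution of \eqref{eq} with $\hat w\geq0$. Then $w$ is even, $\hat w>0$ a.e., $w''(0)<0$, and $|w(x)|<w(0)$ for $x\neq0$.
\end{lemma}

\begin{proof}
As $w$ is real, $\hat w$ and $w$ are even. The $p$-fold convolution $\rho=\hat w*\dots*\hat w$ is continuous, and $m\hat w=\rho$. So $\Omega=\{\rho>0\}$ is open, symmetric and nonempty, and $\hat w>0$ a.e. on $\Omega$. It follows that any sum of $p$ elements of $\Omega$ lies in $\Omega$.

There is $\delta>0$ such that every $\eta\in(-\delta,\delta)$ is a sum of $p-1$ elements of $\Omega$. Indeed, fix $\xi\in\Omega$. For odd $p$, write $\eta=(\xi+\eta)-\xi$ and add pairs $\xi-\xi$. For even $p$, such pairs show that $0\in\Omega$, and we write $\eta=\eta+0+\dots+0$. Therefore $\Omega+(-\delta,\delta)\subset\Omega$, which forces $\Omega=\R$. The remaining claims follow from $w(x)=\int\hat w(\xi)\cos(x\xi)\,d\xi$.
\end{proof}

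We can now complete the square. For \eqref{ode} and odd $\phi$ we have
\begin{equation}\label{QH}
Q_w(\phi)=2\int_0^\infty\left[(\phi'')^2+k\phi\phi''+V\phi^2\right]dx,\qquad V=1-pw^{p-1},
\end{equation}
so the next lemma concerns exactly the quadratic form in \eqref{H}.

\begin{lemma}\label{odd}
Let $w$ be a nontrivial solution of \eqref{eq} with $\hat w\geq0$. If $\phi\in X$ is odd, then $Q_w(\phi)\geq0$, with equality only if $\phi$ is a multiple of $w'$.
\end{lemma}

\begin{proof}
Consider the measure $d\nu=\hat w(\xi_0)\cdots\hat w(\xi_p)\,d\xi_1\cdots d\xi_p$ on $\Sigma$. It is symmetric in the $p+1$ variables, and its density is positive a.e. by Lemma \ref{pos}. The equation $m\hat w=\hat w*\dots*\hat w$ shows that the marginal of $\nu$ in each variable is $m\hat w^2\,d\xi$.

Write $\hat\phi=i\theta\hat w$, where $\theta$ is real and odd. From the marginal and from \eqref{prod},
\[
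A(\phi)=2\pi\int_\Sigma\theta(\xi_0)^2\,d\nu,\qquad\int_\R w^{p-1}\phi^2\,dx=-2\pi\int_\Sigma\theta(\xi_0)\theta(\xi_1)\,d\nu.
\]
In particular $\theta(\xi_j)\in L^2(\nu)$ for each $j$. The square of $\theta(\xi_0)+\dots+\theta(\xi_p)$ has $p+1$ diagonal terms and $p(p+1)$ mixed terms. So the symmetry of $\nu$ gives
\begin{equation}\label{square}
Q_w(\phi)=\frac{2\pi}{p+1}\int_\Sigma\big(\theta(\xi_0)+\dots+\theta(\xi_p)\big)^2\,d\nu\geq0.
\end{equation}

If equality holds, then Lemma \ref{cauchy} applies to $e^{i\theta}$ and to $e^{i\sqrt2\theta}$. Hence there are $\alpha,\alpha'\in\R$ such that, for a.e. $\xi$,
\[
\theta(\xi)-\alpha\xi\in\pi\Z,\qquad\theta(\xi)-\alpha'\xi\in\tfrac{\pi}{\sqrt2}\Z.
\]
Then $(\alpha-\alpha')\xi$ lies in a fixed countable set for a.e. $\xi$, so $\alpha=\alpha'$. The two groups meet only at $0$. Thus $\theta=\alpha\xi$, that is, $\phi=\alpha w'$.
\end{proof}

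To pass from odd to even functions we set $\tilde\phi(x)=\sgn(x)\phi(x)$. The next lemma is the only place where the structure in \eqref{m1} is needed.

\begin{lemma}\label{reflect}
If $\phi\in X$ is even and $\phi(0)=0$, then $\tilde\phi\in X$ and $A(\tilde\phi)\leq A(\phi)$.
\end{lemma}

\begin{proof}
For $v\in H^1$ let $R_\lambda(v)=2\pi\int(\xi^2+\lambda)^{-1}|\hat v|^2\,d\xi$. We have
\[
\frac{(t-1)^2}{t+\lambda}=t-(2+\lambda)+\frac{(1+\lambda)^2}{t+\lambda}.
\]
By Tonelli's theorem, with values in $(-\infty,+\infty]$,
\begin{multline}\label{split}
A(v)=a\|v''\|_2^2+b\|v'\|_2^2+c\|v\|_2^2\\
+\int_{[0,\infty)}\left[\|v'\|_2^2-(2+\lambda)\|v\|_2^2+(1+\lambda)^2R_\lambda(v)\right]d\mu(\lambda).
\end{multline}
The expression in brackets is nonnegative, and the first term is omitted if $a=0$.

Since $\phi(0)=0$, we have $\tilde\phi\in H^1$, $\|\tilde\phi\|_2=\|\phi\|_2$ and $\|\tilde\phi'\|_2=\|\phi'\|_2$. If $a>0$, then $\phi\in H^2$, and $\phi'(0)=0$ because $\phi$ is even. In that case $\tilde\phi\in H^2$ and $\|\tilde\phi''\|_2=\|\phi''\|_2$.

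For $\lambda>0$ the form $R_\lambda$ has the kernel $e^{-\sqrt\lambda|x-y|}/(2\sqrt\lambda)$. Only the quadrants $xy<0$ contribute to the difference, and
\[
R_\lambda(\phi)-R_\lambda(\tilde\phi)=\frac2{\sqrt\lambda}\left(\int_0^\infty e^{-\sqrt\lambda\,x}\phi(x)\,dx\right)^2\geq0.
\]
By monotone convergence, $R_0(\tilde\phi)\leq R_0(\phi)$ as well. The claim follows from \eqref{split}.
\end{proof}

\begin{proposition}\label{key}
Let $w$ be a nontrivial solution of \eqref{eq} with $\hat w\geq0$, and let $\phi\in X$ satisfy $\phi(0)=0$. Then $Q_w(\phi)\geq0$. If in addition $\phi$ is even, of class $C^1$ and not identically zero, then $Q_w(\phi)>0$.
\end{proposition}

\begin{proof}
The even and odd parts of $\phi$ are orthogonal for $Q_w$, and both vanish at $0$. By Lemma \ref{odd} we may assume that $\phi$ is even. Since $\tilde\phi^2=\phi^2$ and $\tilde\phi$ is odd, Lemmas \ref{reflect} and \ref{odd} give
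\[
Q_w(\phi)\geq Q_w(\tilde\phi)\geq0.
\]
If $Q_w(\phi)=0$, then $\phi=\alpha w'$ on $(0,\infty)$ for some $\alpha$. If $\phi$ is also $C^1$, then $0=\phi'(0)=\alpha w''(0)$. Lemma \ref{pos} yields $\alpha=0$.
\end{proof}

The last lemma will be applied both to the linearized equation and to the difference of two solutions.

\begin{lemma}\label{rigid}
Let $w_1,w_2$ be nontrivial solutions of \eqref{eq} with nonnegative Fourier transforms. Suppose that $W\in H^\infty$ satisfies
\begin{equation}\label{W}
W\leq\frac p2\left(w_1^{p-1}+w_2^{p-1}\right),\qquad A(w_1)<\int_\R Ww_1^2\,dx.
\end{equation}
Then $v=0$ is the only even solution of $Lv=Wv$ in $X$.
\end{lemma}

\begin{proof}
Put $B(\phi)=A(\phi)-\int W\phi^2$. By \eqref{W}, $2B\geq Q_{w_1}+Q_{w_2}$ and $B(w_1)<0$. Let $v$ be an even solution. Then $B(\phi+tv)=B(\phi)$ for all $\phi\in X$ and $t\in\R$.

If $v(0)\neq0$, choose $t$ so that $\phi=w_1+tv$ vanishes at $0$. Then $B(\phi)=B(w_1)<0$, against Proposition \ref{key}. Hence $v(0)=0$. Now $B(v)=0$ and $v$ is smooth, so the strict inequality in Proposition \ref{key} gives $v=0$.
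\end{proof}

\section{On uniqueness and nondegeneracy: Proof of Theorem \ref{main}}\label{sec:main}

Set
\[
r=\frac{p+1}2>1,\qquad N(v)=\int_\R v^{p+1}\,dx,\qquad K=\sup\{N(v);\ v\in X,\ A(v)=1\}.
\]
Then $K<\infty$ by the Sobolev embedding. Also $K>0$, as one sees from \eqref{prod} with $\hat v=e^{-\xi^2}/m$. We have
\begin{equation}\label{sob}
N(v)\leq KA(v)^r,\qquad v\in X,
\end{equation}
and we call $v\neq0$ an \emph{extremal} if equality holds. Define $v^\sharp\in X$ by $\widehat{v^\sharp}=|\hat v|$. By \eqref{prod},
\begin{equation}\label{sharp}
A(v^\sharp)=A(v),\qquad N(v^\sharp)\geq N(v).
\end{equation}

\medbreak\noindent\textsc{Step 1: If $\hat v_n\geq0$, $A(v_n)\to1$ and $N(v_n)\to K$, then a subsequence converges in $X$ to an extremal.}

\noindent We have $\|v_n\|_\infty=v_n(0)$, hence $N(v_n)\leq v_n(0)^{p-1}\|v_n\|_2^2$. So $v_n(0)$ stays away from zero. Along a subsequence, $v_n\to v$ weakly in $X$ and locally uniformly, with $v(0)>0$.

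Let $y_n=v_n-v$. Then $A(y_n)\to1-A(v)$. The mixed terms in the expansion of $N(v+y_n)$ are bounded by $C\int|v||y_n|$, which tends to $0$. Thus $N(v_n)=N(v)+N(y_n)+o(1)$, and \eqref{sob} gives
\[
K\leq K\left[A(v)^r+(1-A(v))^r\right].
\]
Since $r>1$ and $0<A(v)\leq1$, we get $A(v)=1$. Therefore $v_n\to v$ in $X$ and $N(v)=K$.

In view of \eqref{sharp}, this proves that there is an extremal with nonnegative Fourier transform.

\medbreak\noindent\textsc{Step 2: The ground states are the solutions that are extremals.}

\noindent An extremal $v$ satisfies $Lv=(A(v)/N(v))\,v^p$, so exactly one positive multiple of $v$ solves \eqref{eq}. Any nontrivial solution $w$ has $A(w)=N(w)$, and its action is $(\frac12-\frac1{p+1})A(w)$. By \eqref{sob},
\begin{equation}\label{level}
A(w)^{r-1}\geq1/K,
\end{equation}
with equality if and only if $w$ is an extremal. Since extremals exist, the claim follows.

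\medbreak\noindent\textsc{Step 3: Every extremal $v$ is a translate of $\epsilon v^\sharp$, where $\epsilon=\pm1$ and $\epsilon^{p+1}=1$.}

\noindent By \eqref{sob} and \eqref{sharp}, $v^\sharp$ is an extremal and $N(v^\sharp)=N(v)$. Step 2 and Lemma \ref{pos} give $|\hat v|>0$ a.e. Let $z=\hat v/|\hat v|$. By \eqref{prod}, the equality $N(v^\sharp)=N(v)$ forces $z(\xi_0)\cdots z(\xi_p)=1$ a.e. on $\Sigma$. Lemma \ref{cauchy} proves the claim.

Combining this with Lemma \ref{pos}, we obtain the following fact.
\begin{equation}\label{center}
\begin{array}{c}
\text{If $v$ is an extremal, then $|v|$ has exactly one point of global maximum,}\\
\text{and $v$ is symmetric about that point.}
\end{array}
\end{equation}

\medbreak\noindent\textsc{Step 4: Proof of i).}

\noindent Let $v_1,v_2$ be extremals with nonnegative Fourier transforms, normalized by $v_1(0)=v_2(0)=1$. The function $d=v_1-v_2$ is even and vanishes at $0$. By Lemma \ref{reflect},
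\[
v=\tfrac12(v_1+v_2)+\tfrac12\tilde d
\]
belongs to $X$. It equals $v_1$ on $[0,\infty)$ and $v_2$ on $(-\infty,0]$. Orthogonality of even and odd functions, Lemma \ref{reflect} and the parallelogram law give
\[
A(v)=\tfrac14A(v_1+v_2)+\tfrac14A(\tilde d)\leq\tfrac14A(v_1+v_2)+\tfrac14A(d)=\frac{A(v_1)+A(v_2)}2.
\]
On the other hand, $v_1$ and $v_2$ are even and $t\mapsto t^r$ is convex, so
\[
N(v)=\frac{N(v_1)+N(v_2)}2=K\,\frac{A(v_1)^r+A(v_2)^r}2\geq KA(v)^r.
\]
Hence $v$ is an extremal. By Lemma \ref{pos}, $|v(x)|<1=v(0)$ for $x\neq0$. Then \eqref{center} shows that $v$ is even, which means that $v_1=v_2$.

By Step 2 there is exactly one ground state $w$ with $\hat w\geq0$. Lemma \ref{pos} and Step 3 give the other assertions in i).

\medbreak\noindent\textsc{Step 5: Proof of ii).}

\noindent The inequality for $Q_w$ is Proposition \ref{key}. The operator $L-pw^{p-1}$ is self-adjoint in $L^2$ with form domain $X$. Its essential spectrum lies in $[c_0,\infty)$ because $w$ vanishes at infinity. The form $Q_w$ is nonnegative on a subspace of codimension one, while
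\[
Q_w(w)=-(p-1)A(w)<0.
\]
So there is exactly one negative eigenvalue, counted with multiplicity.

The kernel contains $w'$ and is the sum of its odd and even parts. The odd part is spanned by $w'$, by Lemma \ref{odd}. The even part is trivial, by Lemma \ref{rigid} with $w_1=w_2=w$ and $W=pw^{p-1}$.

\medbreak\noindent\textsc{Step 6: Proof of iii).}

\noindent Let $w_1,w_2$ be nontrivial solutions with nonnegative Fourier transforms. Their difference is even and solves $Lv=Wv$, where
\[
W=\sum_{j=0}^{p-1}w_1^jw_2^{p-1-j}=p\int_0^1\big(tw_1+(1-t)w_2\big)^{p-1}\,dt.
\]
If $p=2$ or $p$ is odd, then $t\mapsto t^{p-1}$ is convex on $\R$. This gives the first inequality in \eqref{W}. For the second, we use $A(w_1)=\int w_1^{p+1}$, \eqref{prod} and Lemma \ref{pos} to get
\[
\int_\R Ww_1^2\,dx-A(w_1)=\sum_{j=0}^{p-2}\int_\R w_1^{j+2}w_2^{p-1-j}\,dx>0.
\]
Lemma \ref{rigid} yields $w_1=w_2$, and the proof of Theorem \ref{main} is complete. \qed

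\begin{remark}\label{complex}
Let $p$ be odd and let $v=v_1+iv_2\neq0$ with $v_1,v_2\in X$. By Minkowski's inequality and \eqref{sob},
\[
\|v\|_{p+1}^2=\|v_1^2+v_2^2\|_r\leq\|v_1\|_{p+1}^2+\|v_2\|_{p+1}^2\leq K^{1/r}\big(A(v_1)+A(v_2)\big).
\]
Equality requires that each $v_j$ be zero or an extremal, and that $v_1^2$ and $v_2^2$ be proportional. By Theorem \ref{main}, $v_1$ and $v_2$ are then multiples of the same translate of $w$. Arguing as in Step 2, we find that the complex ground states of $Lv=|v|^{p-1}v$ are exactly the functions $e^{i\tau}w(\cdot-x_0)$.

The linearization in the imaginary direction is $L-w^{p-1}$. For $\phi\in X$ write $\hat\phi=\theta\hat w$. With $\nu$ as in Lemma \ref{odd},
\[
A(\phi)-\int_\R w^{p-1}\phi^2\,dx=\pi\int_\Sigma\big|\theta(\xi_0)-\overline{\theta(\xi_1)}\big|^2\,d\nu.
\]
This vanishes only if $\theta$ is a real constant. So $L-w^{p-1}$ is nonnegative and its kernel is spanned by $w$.
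\end{remark}

\section{The global branch and its transversality: The proofs of Theorems \ref{branch} and \ref{trans}}

We first follow the ground state as the symbol varies. A subscript $\kappa$ indicates the objects associated with $m_\kappa$.

\begin{proof}[\textbf{Proof of Theorem \ref{branch}}]
Fix $\kappa_0\in I$ and write $w=w_{\kappa_0}$. The symbols $m_{\kappa_0\pm\varepsilon}$ are positive for some $\varepsilon>0$, so $|m_1|\leq m_{\kappa_0}/\varepsilon$. As $\kappa_0$ is arbitrary, all the forms $A_\kappa$ are equivalent. Moreover $A_\kappa/A_{\kappa_0}\to1$ uniformly on $X\setminus\{0\}$ as $\kappa\to\kappa_0$, and hence $K_\kappa\to K_{\kappa_0}$.

Let $\kappa_n\to\kappa_0$. Equality in \eqref{level} shows that $A_{\kappa_n}(w_{\kappa_n})\to A_{\kappa_0}(w)$. The functions $w_{\kappa_n}/A_{\kappa_n}(w_{\kappa_n})^{1/2}$ satisfy the hypotheses of Step 1 of Section \ref{sec:main} for $m_{\kappa_0}$. So every subsequence of $(w_{\kappa_n})$ has a further subsequence that converges to a ground state with nonnegative Fourier transform. By uniqueness, $w_{\kappa_n}\to w$ in $X$.

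Consider the polynomial map
\[
\Phi:I\times X\times\R\to X^*\times\R,\qquad\Phi(\kappa,v,\tau)=\Big(L_\kappa v-v^p+\tau w',\ \int_\R vw'\,dx\Big).
\]
Its derivative in $(v,\tau)$ at $(\kappa_0,w,0)$ is
\[
(\phi,t)\mapsto\Big((L_{\kappa_0}-pw^{p-1})\phi+tw',\ \int_\R\phi w'\,dx\Big).
\]
This is a compact perturbation of an isomorphism. If $(\phi,t)$ is in its kernel, testing with $w'$ gives $t=0$, and then Theorem \ref{main} ii) gives $\phi=0$. By the analytic implicit function theorem, the zeros of $\Phi$ near $(\kappa_0,w,0)$ form an analytic curve parametrized by $\kappa$. Since $w_\kappa$ is even and continuous in $\kappa$, this curve is $(\kappa,w_\kappa,0)$.

Finally, let $(\kappa,v)$ be a solution close to $(\kappa_0,w)$. The function $y\mapsto\int w(x+y)w'(x)\,dx$ has a simple zero at $y=0$. Hence $\int v(x+y)w'(x)\,dx=0$ for some small $y$. Then $(\kappa,v(\cdot+y),0)$ is a zero of $\Phi$ close to $(\kappa_0,w,0)$, so $v(\cdot+y)=w_\kappa$.
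\end{proof}

We now return to the function $H$ in \eqref{H}. Its pointwise monotonicity controls the tails, and \eqref{square} controls the rest.

\begin{proof}[\textbf{Proof of Theorem \ref{trans}}]
\textit{Proof of i).} Suppose that $\phi(0)=0$ and that $\phi$ is bounded on $(0,\infty)$. By Lemma \ref{tail} below, $\phi\in H^4(0,\infty)$ and $H(x)\to0$ as $x\to+\infty$. The odd extension $\phi_o$ of $\phi|_{(0,\infty)}$ belongs to $X=H^2(\R)$. By \eqref{H}, \eqref{QH} and Lemma \ref{odd},
\[
-H(0)=\int_0^\infty H'\,dx=\tfrac12Q_w(\phi_o)\geq0.
\]
Equality would give $\phi=\alpha w'$ on $(0,\infty)$, and hence on $\R$ by uniqueness for the initial value problem. This is excluded, so $H(0)<0$. That proves the first assertion. The second follows by considering $\phi(-x)$, which solves \eqref{lin} and has the opposite value of $H(0)$.

\medbreak\noindent\textit{Proof of ii).} If $\phi$ is bounded on $\R$, then Lemma \ref{tail}, applied to $\phi(\pm x)$, gives $\phi\in H^4(\R)$. By Theorem \ref{main} ii), $\phi$ is a multiple of $w'$, a contradiction.

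Equation \eqref{ode} is a Hamiltonian system in $\R^4$ with energy
\[
\mathcal E=w'w'''-\frac12(w'')^2+\frac k2(w')^2+\frac{w^2}2-\frac{w^{p+1}}{p+1}.
\]
For $|k|<2$ the roots of $\lambda^4+k\lambda^2+1$ are neither real nor purely imaginary, so the origin is a saddle-focus. Its stable and unstable manifolds are surfaces in the level $\{\mathcal E=0\}$, which is a three-dimensional manifold near the orbit of $w$. A vector tangent to both surfaces at a point of this orbit is the initial value of a solution of \eqref{lin} that is bounded on $\R$. By the first part, this vector points in the direction of the flow. So the two tangent planes meet in a line, and together they span the tangent space of the level.
\end{proof}

\begin{lemma}\label{tail}
Let $|k|<2$ and let $V$ be continuous with $V(x)\to1$ as $x\to+\infty$. If a solution $\phi$ of \eqref{lin} is bounded on $(0,\infty)$, then $\phi\in H^4(0,\infty)$ and $H(x)\to0$ as $x\to+\infty$.
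\end{lemma}

\begin{proof}
The equation and interpolation on intervals of unit length show that $\phi',\phi''$ and $\phi'''$ are bounded on $(0,\infty)$. Hence $H$ is bounded there. For large $x$ the discriminant $k^2-4V(x)$ is below a negative constant, so \eqref{H} gives
\[
H'\geq c_1\big(\phi^2+(\phi'')^2\big)\quad\text{for some }c_1>0.
\]
It follows that $\phi,\phi''\in L^2(0,\infty)$. By \eqref{lin}, $\phi''''\in L^2(0,\infty)$ too. Thus $\phi\in H^4(0,\infty)$, and $\phi,\dots,\phi'''$ tend to zero at $+\infty$.
\end{proof}

\end{document}
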